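\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary}
\newtheorem*{QA}{Quasi-Additivity Law}
\newtheorem*{CL}{Covering Lemma}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\sm}{\setminus}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\mmod}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Beau bounds via circle domains]
{Beau bounds for primitive renormalization via circle domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

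\begin{document}

\begin{abstract}
We give a short proof of the theorem of Kahn, Kapiamba, and Lyubich that
parabolically bounded families of prime primitive types have beau bounds.
The proof does not use the parabolically bounded condition, so it gives beau
bounds for the family of all primitive types. We uniformize the complement of
the small Julia sets by a circle domain, and combine two elementary facts about
disjoint round disks with the Quasi-Additivity Law and the Covering Lemma.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about local connectivity of the Mandelbrot set $\MM$ (MLC)
at infinitely renormalizable parameters rests on \emph{a priori} bounds, that
is, on lower bounds for the moduli of the successive renormalizations.
Lyubich \cite{Ly97} showed that such bounds imply MLC under a secondary limbs
condition, and proved them for high type. Kahn \cite{K06} proved them for bounded
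primitive type by analyzing what happens when the moduli are very small. The
basic tools of this \emph{near-degenerate regime} are the Quasi-Additivity Law
and the Covering Lemma of Kahn and Lyubich \cite{KL:QA}. They led to bounds for
primitive types that stay away from the main molecule
\cite{KL:decorations,KL:molecules}, and later for all bounded types \cite{DL}.
See \cite{Du} for a survey.

Primitive types that converge to the cusp of $\MM$ were treated in a special
case in \cite{KL:eyes}. Kahn, Kapiamba, and Lyubich \cite{KKL} then proved beau
bounds for every \emph{parabolically bounded} family of prime primitive types.
Such a family is a finite union of single types and of sequences obtained from
one type by inserting more and more limbs at the $\alpha$ fixed point. Their
paper is the closest predecessor of this one, and contains the only proof of
that theorem known to us. It combines Kahn's theorem for pseudo-quadratic-like
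maps with a uniform thick-thin decomposition, a calculus of weighted arc diagrams
on Hubbard trees, the Wanderers Theorem, and a long analysis of waves.

In this article we give a proof that needs none of these. Apart from classical
function theory and the basic properties of small Julia sets, it quotes only
the two results of \cite{KL:QA}, which are stated in Appendix \ref{app}.

\subsection{Statement of the main result}

The modulus of a quadratic-like map $f\colon U'\to U$ is
$\mmod f=\mmod(U\sm\overline{U'})$. A renormalization is \emph{primitive} if its
small Julia sets are pairwise disjoint. As usual, we regard a renormalization as
a germ at its filled Julia set, and say that it has modulus at least $\mu$ if
some quadratic-like representative does.

\begin{thmA}
There is an absolute constant $\mu>0$, and for every $m>0$ there are
$\mu_0(m)>0$ and $n_0(m)$, with the following property. Let $f$ be a
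quadratic-like map with $\mmod f\ge m$ that admits $n\ge1$ successive primitive
renormalizations. Then the $n$th renormalization has modulus at least
$\mu_0(m)$. If $n\ge n_0(m)$, it has modulus at least $\mu$.
\end{thmA}

In other words, the family of all primitive types has \emph{beau bounds}. So does
each of its subfamilies, and we recover the main theorem of \cite{KKL}.

\begin{corA}[{\cite[Theorem A]{KKL}}]
Beau bounds hold for all parabolically bounded families of prime primitive types.
\end{corA}

Theorem A comes from an estimate for a single renormalization of arbitrary
period. For a compact set $K$ in a domain $V$, let $\WW(V,K)$ be the extremal
width of the paths in $V\sm K$ that join $K$ to $\dd V$. Suppose that
$f\colon U'\to U$ is primitively renormalizable with small Julia sets
$K_0,\dots,K_{p-1}$. A \emph{collar} of $K_j$ is a simply connected domain
$B\subset U$ that contains $K_j$ and avoids the other $K_i$. We set
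\[
 W_j=\inf_B\WW(B,K_j),\qquad W=\max_j W_j,
\]
where the infimum is over all collars of $K_j$.

\begin{thmB}
There is an absolute constant $C$ such that, for every primitive renormalization
of every quadratic-like map,
\[
 W\le C\max\Bigl(1,\ \max_j\WW(U,K_j)\Bigr).
\]
\end{thmB}

\subsection{Outline of the proof}

Write $U^n=f^{-n}(U)$, and suppose that $W$ is much larger than the right-hand
side in Theorem B. A path is \emph{vertical} if it joins a small Julia set to the
outer boundary and avoids the other small Julia sets. After replacing $U$ by some
$U^n$, we may assume that the vertical paths from each $K_j$ have width much less
than $W$, while in $U^1$ the vertical paths from some $K_j$ have width greater
than $2$. We then estimate the widths $\WW(U^{Lp},K_j)$, for a fixed large $L$,
in two incompatible ways. Both estimates start by using Koebe's theorem to turn
the small Julia sets into round disks.

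\emph{All these widths are small compared to $W$.} Among any large collection of
disjoint round disks, some circle surrounds about $n$ of them and meets only
$O(\sqrt n)$. This is the geometric form of the planar separator theorem
\cite{MTTV}, for which we follow Har-Peled's argument \cite{HP}. The
Quasi-Additivity Law then gives a disk $V$ that contains boundedly many small
Julia sets and lies at a relatively large extremal distance around one of them.
We know nothing about the isotopy class of $V$, but its pullbacks over $L$
periods have bounded degree. So the Covering Lemma carries the estimate to every
$K_j$. The joint use of these two tools on domains of bounded degree comes from
\cite{KL:decorations,KL:molecules}; here the circle domain, rather than the
puzzle, supplies the domain.

\emph{One of these widths is comparable to $W$.} The smallest round disk has
boundedly many neighbors, so a rectangle of width comparable to $W$ leaves the
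corresponding small Julia set. Suppose that most of it stays in $U^{Lp}$. No arc
between two small Julia sets is invariant, so each pullback by $f^p$ cuts a new
piece off almost every leaf. The vertical paths keep the rectangle from wrapping
around under iteration, so each generation of pieces has width $O(W)$. By the
series law the rectangle has width $O(W/L+L)$, which is a contradiction. This is
a local version of the entropy argument of \cite{K06}. It does not require the
rectangle to be aligned with the Hubbard tree.

No constant depends on $p$. We can therefore apply Theorem B directly to $f$ and
its $n$th renormalization, with no induction on the level.

Section \ref{sec:prelim} collects the preliminaries. In Section \ref{sec:beau} we
reduce both theorems to the two estimates above, which are proved in Sections
\ref{sec:upper} and \ref{sec:lower}.

\subsection{Future perspective}

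Bounds for general near-parabolic, near-neutral, and virtually satellite
primitive types are listed as open in \cite[\S1.3]{KKL}. Theorem A provides them.
It says nothing about satellite types, for which quadratic-like bounds can fail
\cite{Mi}. We also do not revisit the passage from bounds to MLC. For
parabolically bounded families, that step is made in \cite[Theorems B and C]{KKL}
using a separate estimate on the geometry of puzzles, and it does not depend on
how the bounds were obtained. For general primitive types, the bounds alone are
not known to imply MLC.

\subsection{Terminology and notation}

We use the following conventions.
\begin{itemize}
\item A \emph{disk} is a bounded simply connected domain in $\C$, unless it is
called round. A \emph{continuum} has more than one point.
\item $\WW(\Gamma)$ is the extremal width of a path family $\Gamma$. Its standard
properties (W1)--(W4) are listed in Appendix \ref{app}.
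\item $x\gg_\delta y$ means that $x\ge Cy$ for a sufficiently large $C$ depending
only on $\delta$. Constants in $O(\cdot)$ are absolute.
\end{itemize}

\section{Small Julia sets}\label{sec:prelim}

We fix a quadratic-like map $f\colon U^1\to U=U^0$ with critical point $0$, and a
primitive renormalization of period $p\ge2$, which need not be prime. We write
$g=f^p$. The small (filled) Julia sets $K_j$, $j\in\Z/p\Z$, are disjoint full
continua. We have $0\in K_0$ and $f(K_j)=K_{j+1}$, and $K_j$ is a component of
$f^{-1}(K_{j+1})$; see \cite[Chapter 7]{McM94}. Let
\[
 \KK=\bigcup_jK_j,\qquad S=U\sm\KK.
\]
Each $U^n=f^{-n}(U)$ is a disk. We have $f^{-n}(S)\subset S$, and
$f^n\colon f^{-n}(S)\to S$ is an unbranched covering.

\subsection{Collars}

\begin{lemma}\label{lem:collar}
Let $B$ be a collar of $K_{j+n}$, and let $B'$ be the component of $f^{-n}(B)$
containing $K_j$. Then $B'$ is a collar of $K_j$ and $B'\cap f^{-n}(\KK)=K_j$.
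The covering $f^n\colon B'\sm K_j\to B\sm K_{j+n}$ has degree $2^r$, where $r$ is
the number of multiples of $p$ among $j,\dots,j+n-1$. Moreover, $W/2\le W_j\le W$
for all $j$.
\end{lemma}

\begin{proof}
By induction it suffices to take $n=1$. If $j\ne0$, then $B$ omits the critical
value and $f\colon B'\to B$ is univalent. If $j=0$, then this map has degree $2$
and its critical value lies in $K_1$. In both cases the preimage of $K_{j+1}$ in
$B'$ is connected, so it equals $K_j$. Since $\KK\subset f^{-1}(\KK)$, the disk
$B'$ is a collar. It follows that $W_1\le W_2\le\dots\le W_p=W_0\le2W_1$.
\end{proof}

For each $j$ we fix a collar $B_j$ of width at most $2W$, and let $B_j'$ be the
component of $g^{-1}(B_j)$ containing $K_j$. Thus
\begin{equation}\label{eq:collars}
 \WW(B_j,K_j)\le2W,\qquad \WW(B_j',K_j)\le4W,\qquad B_j'\cap g^{-1}(\KK)=K_j.
\end{equation}

\subsection{Vertical paths}

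Let $\VV_j^n$ be the family of paths in $U^n\sm\KK$ from $K_j$ to $\dd U^n$, and
set
\[
 a_n=\max_j\WW(\VV_j^n)>0.
\]
Every path in $\VV_j^n$ has an initial segment in $\VV_j^{n+1}$. Every path in
$\VV_{j+s}^n$ has an $f^s$-lift in $\VV_j^{n+s}$, and it has two such lifts if
$s=p$. So (W1) and (W3) give
\begin{equation}\label{eq:vertical}
 \WW(\VV_j^p)\ge a_1\ \text{ for all } j,\qquad a_{n+p}\ge2a_n .
\end{equation}
For the first inequality, lift the widest of the families $\VV_i^1$ to $K_j$ by
some $f^s$ with $0\le s<p$, and take initial segments.

\subsection{The circle model}

By Koebe's theorem \cite{Ko}, every finitely connected planar domain is
conformally equivalent to one bounded by circles and points. Since $S$ has no
punctures, it is equivalent to a domain
\[
 \Omega=D\sm\bigcup_jD_j,
\]
where $D$ is an open round disk and the $D_j\subset D$ are disjoint closed round
disks. The circle $\dd D_j$ corresponds to $K_j$, and $\dd D$ corresponds to
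$\dd U$. We identify $S$ with $\Omega$, and regard these circles as the ideal
boundary of $S$. Paths in $S$ that have no endpoint on the ideal boundary are not
rectifiable in $\Omega$, so we may ignore them when computing widths. Homotopies
of paths in $S$ are proper: the endpoints may slide along the ideal boundary.

\subsection{Invariant arcs}

The following consequence of primitivity is familiar from \cite{K06}. We include
a proof.

\begin{lemma}\label{lem:arcs}
Let $\beta$ be a path in $g^{-1}(S)$ from $K_i$ to $K_j$, where $i\ne j$. Then
$\beta$ and $g\circ\beta$ are not homotopic in $S$.
\end{lemma}

\begin{proof}
Let $S'=g^{-1}(S)$ and let $\pi'\colon\D\to S'$ be a universal covering. Then
$\pi=g\circ\pi'$ is a universal covering of $S$. A $\pi'$-lift $\tilde\beta$ of
$\beta$ joins two open arcs $I,J\subset\dd\D$ that cover the ideal boundaries of
$K_i$ and $K_j$. These arcs are distinct gaps of the limit set of the deck group,
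which is a Cantor set, so they have disjoint closures.

Lift the inclusion $S'\subset S$ to $\phi\colon\D\to\D$, so that
$\pi\circ\phi=\pi'$. Then $\tilde\beta$ is a $\pi$-lift of $g\circ\beta$, and
$\phi\circ\tilde\beta$ is a $\pi$-lift of $\beta$. If these two paths are
homotopic in $S$, we can choose $\phi$ so that $\phi\circ\tilde\beta$ also runs
from $I$ to $J$. Since $S'$ and $S$ coincide near $K_i$ and $K_j$, the map $\phi$
extends continuously to $I\cup J$, with $\phi(I)\subset I$ and $\phi(J)\subset J$.

By reflection, $\phi$ extends to a holomorphic self-map of the annulus
$\hat\C\sm(\dd\D\sm(I\cup J))$, which has finite modulus. A path from $I$ to $J$
and its reflection together generate the fundamental group of this annulus, so
the extension is a homotopy equivalence. By the Schwarz Lemma it is an
automorphism. Hence $\phi(\D)=\D$ and $S'=S$, which is false.
\end{proof}

\section{Beau bounds}\label{sec:beau}

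In this section we deduce Theorems A and B from the following two propositions.

\begin{prop}\label{prop:upper}
For any integer $L\ge1$ and any $\tau\in(0,1)$, if $W\gg_{L,\tau}\max(1,a_0)$,
then $\WW(U^{Lp},K_i)\le\tau W$ for all $i$.
\end{prop}

\begin{prop}\label{prop:lower}
Let $C_0=3600$. If $a_1>2$, then there is a small Julia set $K_*$ such that, for
every integer $k\ge1$,
\[
 W\le C_0\Bigl(k+\frac Wk+\WW\bigl(U^{(k+1)p},K_*\bigr)\Bigr).
\]
\end{prop}

\begin{proof}[Proof of Theorem B]
By \eqref{eq:vertical}, there is a least $n\ge0$ with $a_{n+1}>2$. Either $n=0$
or $a_n\le2$, so
\[
 a_n\le\max(2,a_0)\le\max\Bigl(2,\ \max_j\WW(U,K_j)\Bigr).
\]
Replacing $f$ by its restriction $U^{n+1}\to U^n$ can only increase $W$. It
therefore suffices to prove that $W=O(\max(1,a_0))$ when $a_1>2$.

Take $k=3C_0$, $L=k+1$, and $\tau=1/(3C_0)$. If the hypothesis of Proposition
\ref{prop:upper} fails for these absolute constants, we are done. If it holds,
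the two propositions give $W\le C_0k+\frac13W+\frac13W$, so $W\le9C_0^2$.
\end{proof}

To obtain Theorem A we must turn collars into fundamental annuli. This step is
well known (compare \cite[Theorem 4.10]{McM96} and \cite[Theorem 7.3]{K06}), and
has a short proof.

\begin{lemma}\label{lem:ql}
For every $M$ there is $\nu(M)>0$ such that, if $W\le M$, then the
renormalization $g$ has modulus at least $\nu(M)$.
\end{lemma}

\begin{proof}
Consider the annular covers of $S$ and of $S'=g^{-1}(S)$ that correspond to a
loop around $K_0$. We write them as flat cylinders
\[
 \mathbb A=(\R/\ell\Z)\times(0,1),\qquad \mathbb A'=(\R/2\ell\Z)\times(0,1),
\]
with height $y$ and with $K_0$ at the bottom, so that $g$ lifts to the natural
projection. For every collar $B$ of $K_0$, the annulus $B\sm K_0$ lifts to
$\mathbb A$. Hence $\ell\le M$. The lower halves $\{y<1/2\}$ embed in $S$ and
$S'$ as the regions between $K_0$ and the closed geodesics around it. Adding
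$K_0$ to them, we get Jordan disks $V$ and $V'$ such that $g\colon V'\to V$ is
proper of degree $2$.

The inclusion $S'\subset S$ lifts to a homotopy equivalence
$\iota\colon\mathbb A'\to\mathbb A$ that takes bottom to bottom. The harmonic
function $u=y-y\circ\iota$ on $\mathbb A'$ vanishes at the bottom and has
nonnegative lower limit at the top, so $u\ge0$. Its flux through a horizontal
circle is $2\ell-\ell=\ell$, so its mean over the circle $\{y=1/2\}$ is $1/4$.
This circle has length at most $2M$, so Harnack's inequality gives
$u\ge c(M)>0$ on it. By the maximum principle, $\iota$ maps $\{y\le1/2\}$ into
$\{y\le1/2-c(M)\}$. Hence $g\colon V'\to V$ is quadratic-like with modulus at
least $c(M)/M$. Its filled Julia set is $K_0$, which is full and completely
invariant.
\end{proof}

\begin{proof}[Proof of Theorem A]
For $1\le s\le n$, the $s$th renormalization is a primitive renormalization of
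$f$ itself. We call its small Julia sets the sets of \emph{level} $s$. Each such
set $K$ satisfies $\WW(U,K)\le1/m$. By Theorem B, we have
$W\le M:=C\max(1,1/m)$ at every level, so we can take $\mu_0(m)=\nu(M)$.

It remains to show that $\WW(U,K^n)\le1$ for every set $K^n$ of level $n$, once
$n\ge n_0(m)$. Theorem B and Lemma \ref{lem:ql} then give the absolute bound
$\mu=\nu(C)$.

Normalize conformally so that $U=\D$ and the origin lies in the filled Julia set
of $f$. This set is then contained in $\{|z|\le r\}$ for some $r=r(m)<1$. Let
$K^1\supset\dots\supset K^n$ be the sets of levels $1,\dots,n$ that contain
$K^n$. For $s<n$, choose a point $z_s\in K^s$ in a set of level $s+1$ other than
$K^{s+1}$. An annulus of modulus at least $1/(2M)$ separates $K^{s+1}$ from $z_s$
and $\infty$. By Teichm\"uller's estimate \cite[Chapter 4]{Ah},
\[
 \dist(z_s,K^{s+1})\ge c\diam K^{s+1}\ge c\diam K^n
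\]
for some $c=c(m)>0$. Since $z_t\in K^{s+1}$ for $t>s$, the points
$z_1,\dots,z_{n-1}\in\D$ are at mutual distance at least $c\diam K^n$. Comparing
areas, we see that $\diam K^n\to0$ as $n\to\infty$, at a rate that depends only
on $m$. Hence
\[
 \WW(U,K^n)\le\frac{2\pi}{\log\bigl((1-r)/\diam K^n\bigr)}\le1
\]
for $n\ge n_0(m)$.
\end{proof}

\section{A separating disk}\label{sec:upper}

In this section we prove Proposition \ref{prop:upper}. The main step is to find
one good disk.

\begin{lemma}\label{lem:disk}
For every $\delta\in(0,1)$ there is $N$ with the following property. If
$W\gg_\delta\max(1,a_0)$, then some disk $V\subset U$ contains at most $N$ small
Julia sets, avoids the others, and satisfies $\WW(V,K_j)\le\delta W$ for some
$K_j\subset V$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Take $\delta=\tau^2/(6\cdot4^{L+1})$, and let $N$, $V$, and $K_j$ be given by
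Lemma \ref{lem:disk}. Let $B$ be the component of $B_j\cap V$ containing $K_j$.
It is a collar of $K_j$, and $\WW(B,K_j)\le2W+\delta W\le3W$ by (W1).

Given $i$, choose $n$ with $Lp\le n<(L+1)p$ and $f^n(K_i)=K_j$. Let $V'$ and $B'$
be the components of $f^{-n}(V)$ and $f^{-n}(B)$ containing $K_i$. By Lemma
\ref{lem:collar}, the map $f^n\colon B'\to B$ has degree $d\le2^{L+1}$, and the
preimage of $K_j$ in $B'$ is $K_i$.

We bound the degree on $V'$ as in \cite[\S5]{KKL}. It doubles at each time
$0\le s<n$ with $0\in f^s(V')$, and for such $s$ we have $f^{n-s}(0)\in V$. Each
small Julia set contains $f^t(0)$ for at most $L+1$ values of $t\in[1,n]$. Hence
$f^n\colon V'\to V$ has degree at most $2^{(L+1)N}$, which depends only on $L$
and $\tau$.

Let $w=\WW(V',K_i)$, and suppose that $w>\tau W$. Then
$\WW(B,K_j)\le3W<3w/\tau$. Since $W\gg_{L,\tau}1$, the Covering Lemma applies
with $\eta=\tau/3$ and gives
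\[
 w\le\frac6\tau\,d^2\,\WW(V,K_j)\le\frac6\tau\,4^{L+1}\delta W=\tau W,
\]
a contradiction. As $V'\subset U^{Lp}$, we conclude that
$\WW(U^{Lp},K_i)\le w\le\tau W$.
\end{proof}

For Lemma \ref{lem:disk} we need the following form of the separator theorem,
taken with its proof from \cite{HP}.

\begin{lemma}\label{lem:ring}
Given at least $n\ge2$ disjoint closed round disks, there is a closed round ring
$R$ with the following properties.
\begin{enumerate}
\item The paths crossing $R$ have width $O(\sqrt n)$.
\item The ring $R$ meets $O(\sqrt n)$ of the disks.
\item The number of disks surrounded by $R$ and disjoint from it is at least
$n-O(\sqrt n)$ and at most $O(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $\overline\D$ is a smallest closed round disk containing at
least $n$ of the centers. Any round disk of radius $1/2$ contains fewer than $n$
centers, so $\{|z|\le3\}$ contains $O(n)$ of them.

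Consider the disks that meet $\{|z|\le2\}$. Let $r_j$ be their radii, and put
$\rho_j=\min(r_j,1)$. The $j$th disk contains a round disk of radius $\rho_j$
inside $\{|z|\le4\}$, so $\sum\rho_j^2\le16$. Thus at most $16$ of these disks
have $r_j\ge1$, and the others have their centers in $\{|z|\le3\}$. So there are
$O(n)$ of them, and $\sum\rho_j=O(\sqrt n)$ by the Cauchy--Schwarz inequality.

Divide $\{1\le|z|\le2\}$ into $q=\lceil\sqrt n\,\rceil$ rings of thickness $1/q$.
The $j$th disk meets at most $2q\rho_j+2$ of them. Hence some ring $R$ meets at
most $\sum(2\rho_j+2/q)=O(\sqrt n)$ disks. This gives (2), and (1) is clear.
A disk that is centered in $\overline\D$ and misses $R$ is surrounded by $R$,
which gives (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:disk}]
Let $n$ be a large integer, depending only on $\delta$. If $p<n$, take $V=U$.
Every path from $K_j$ to $\dd U$ ends with a path in some $\VV_i^0$, so
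$\WW(U,K_j)\le na_0\le\delta W$.

Suppose that $p\ge n$, and apply Lemma \ref{lem:ring} to the disks $D_j$ of the
circle model. Let $J$ be the set of indices of the disks in (3), so that
$|J|\ge n/2$. Let $\Delta$ be the open round disk bounded by the outer circle of
$R$. To the convex set $\Delta\cap D$ we attach a slightly larger open round disk
around each $D_j$ that meets $\overline\Delta$. The result is simply connected.
Replacing each of these $D_j$ by $K_j$, we obtain a disk $V\subset U$. It
contains $O(n)$ small Julia sets and avoids the others.

Consider a path in $V$ from $K_J=\bigcup_{j\in J}K_j$ to $\dd V$. If it meets some
$K_i$ with $i\notin J$, then $D_i$ meets $R$, and the path crosses $B_i\sm K_i$.
Otherwise, its part after the last visit to $K_J$ lies in $S$. This part either
crosses $R$ or belongs to $\VV_j^0$ for some $j\in J$. By (W1),
\eqref{eq:collars}, and $W\ge1$,
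\[
 X:=\WW(V,K_J)\le O(\sqrt n)\,W+O(\sqrt n)+|J|a_0
 \le\Bigl(O(n^{-1/2})+\frac{a_0}W\Bigr)|J|W.
\]

Let $Y$ and $Z$ be as in the Quasi-Additivity Law, for the sets $K_j\subset V$
with $j\in J$. Suppose that $\WW(V,K_j)>\delta W$ for every $j\in J$, so that
$Y>\delta|J|W$. A path from $K_j$ to another small Julia set crosses
$B_j\sm K_j$, so
\[
 Z\le Y+2|J|W\le(1+2/\delta)Y.
\]
Since $|J|=O(n)$ and $W\gg_\delta1$, the Law applies and gives
$Y\le2(1+2/\delta)X$. Therefore
\[
 \delta<2(1+2/\delta)\Bigl(O(n^{-1/2})+\frac{a_0}W\Bigr).
\]
This is false when $n\gg_\delta1$ and $W\gg_\delta a_0$.
\end{proof}

\section{The smallest disk}\label{sec:lower}

In this section we prove Proposition \ref{prop:lower}.

\subsection{An annulus with few neighbors}

Let $D_*$ be a smallest of the round disks $D_j$, and let $K_*$ be the
corresponding small Julia set. Normalize the circle model so that
$D_*=\overline\D$, and set
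\[
 A=\Omega\cap\{|z|<2\}.
\]
Every $D_j$ has radius at least $1$. Since $p\ge2$, the disk $D$ has radius
greater than $2$. So no boundary circle of $\Omega$ other than $\dd D_*$ is
contained in $\{|z|\le2\}$, and those that meet $\{|z|<2\}$ do so in a single
crosscut. For each such circle, the corresponding component of $\C\sm\Omega$
contains a unit disk inside $\{|z|\le4\}$. Hence there are at most $15$ of them.

Thus $A$ is an annulus and $A\cup K_*$ is a collar of $K_*$. The outer boundary of
$A$ consists of one arc from each of at most $15$ boundary circles of $\Omega$,
together with \emph{free arcs} on $\{|z|=2\}$. We call a small Julia set a
\emph{neighbor} if its circle contributes an arc. We will use two properties of
$A$.
\begin{enumerate}
\item[(A1)] The paths in $A$ from $K_*$ to the free arcs have width at most
$2\pi/\log2<10$.
\item[(A2)] Any two paths in $A$ from $K_*$ to the same neighbor are homotopic
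in $S$.
\end{enumerate}
Property (A2) holds because the neighbor contributes a single arc, and the
starting point may slide around $\dd D_*$.

We uniformize $A$ as a flat cylinder $(\R/w\Z)\times(0,1)$, with $K_*$ at the
bottom. By Lemma \ref{lem:collar}, $w\ge W/2$. The \emph{leaf} over $x$ is the
path $\gamma_x(t)=(x,t)$. By (W2), the width of a family of leaves is the measure
of its base.

\subsection{A wide rectangle}

Fix $k\ge1$, and write
\[
 U^*=U^{(k+1)p},\qquad \omega=\WW(U^*,K_*),\qquad
 \lambda=\frac{w-10}{15}-\omega-3 .
\]
We will show that
\begin{equation}\label{eq:goal}
 \lambda\le22k+\frac{120\,W}k .
\end{equation}
This implies Proposition \ref{prop:lower}, because
$W\le2w=110+30\omega+30\lambda$. We may assume that $\lambda>0$, and in particular
that $w>10$.

By (A1), the leaves that end on one of the at most $15$ non-free arcs fill a
rectangle of width at least $(w-10)/15$. The leaves that are not contained in
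$U^*$ have width at most $\omega$. So this rectangle contains a family of leaves
in $U^*$ of width at least $\lambda+3$. In particular, it ends on a neighbor and
not on $\dd U$.

The part of the rectangle between two of these leaves is a bounded plane domain
whose boundary lies in the two leaves and $\KK$. It is therefore contained in the
disk $U^*$. So we can choose a closed interval $I\subset\R/w\Z$ of length
$\lambda$ such that the leaves over the closed $1$-neighborhood of $I$ form a
rectangle $Q\subset U^*$ ending on a neighbor. We regard $I$ as an arc of the
ideal boundary of $K_*$, on which $g$ acts as a double covering.

\begin{lemma}\label{lem:wrap}
For $0\le l\le k$, the set $g^l(I)$ is not the whole ideal boundary of $K_*$.
\end{lemma}

\begin{proof}
Otherwise every path in $\VV_*^p$ has a $g^l$-lift that starts in $I$. By (W3),
\eqref{eq:vertical}, and the hypothesis $a_1>2$, these lifts have width greater
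than $2$. Each of them lies in $S$ and tends to $\dd U^{(l+1)p}$, which is
disjoint from $U^*$. So it leaves $Q$ through a vertical side, and on the way it
crosses one of the two unit squares at the ends of $Q$. By (W1), the paths that
do this have width at most $2$.
\end{proof}

\subsection{Cutting the leaves}

For $0\le l\le k$, let $A^l$ be the component of $g^{-l}(A)$ adjacent to $K_*$.
By Lemma \ref{lem:collar}, it is a flat cylinder $(\R/2^lw\Z)\times(0,1)$ on which
$g^l$ is the natural projection to $A$. By Lemma \ref{lem:wrap}, the arc $I$ has
length less than $w$ on the bottom of $A^l$. Let $P_l\subset A^l$ be the rectangle
over its $1$-neighborhood, in the flat metric of $A^l$. Since $w+2<2w$,
\begin{equation}\label{eq:two}
 g^l\text{ is at most two-to-one on }P_l .
\end{equation}

For $x\in I$, let $\gamma_x^l=\gamma_x|_{(0,t_l(x))}$ be the maximal initial
segment of $\gamma_x$ that lies in $A^l$. Thus $t_0(x)=1$. The path
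$g^l\circ\gamma_x^l$ crosses $A$. Since $\gamma_x\subset U^*$, it does not end on
$\dd U$, so it ends on a neighbor or on a free arc. Let $E$ be the set of
$x\in I$ such that, for every $0\le l\le k$, the segment $\gamma_x^l$ stays in
$P_l$ and $g^l\circ\gamma_x^l$ ends on a neighbor.

This condition always holds for $l=0$. For each $l\ge1$, the segments that leave
$P_l$ cross one of two unit squares of $A^l$, so they have width at most $2$. The
segments that stay in $P_l$ and whose images end on a free arc have width at most
$20$, by (A1), \eqref{eq:two}, and (W4). Hence
\begin{equation}\label{eq:E}
 |E|\ge\lambda-22k .
\end{equation}

\begin{lemma}\label{lem:cut}
For $0\le l<k$, we have $t_{l+1}<t_l$ on $E$, and
\[
 \int_E\frac{dx}{t_l(x)-t_{l+1}(x)}\le120\,W .
\]
\end{lemma}

\begin{proof}
Let $x\in E$. The segment $\gamma_x^l$ avoids $g^{-l}(\KK)$ and ends on it. So
$t_l$ is the first time at which $\gamma_x$ reaches $g^{-l}(\KK)$, where we count
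$t=1$ as reaching $\KK$. Since $g^{-l}(\KK)\subset g^{-l-1}(\KK)$, we have
$t_{l+1}\le t_l$.

The path $\beta=g^l\circ\gamma_x^l$ runs in $A$ from $K_*$ to a neighbor $K_i$.
If $t_{l+1}=t_l$, then $g\circ\beta=g^{l+1}\circ\gamma_x^{l+1}$ runs in $A$ from
$K_*$ to $g(K_i)=K_i$. By (A2) it is homotopic to $\beta$, which contradicts Lemma
\ref{lem:arcs}. Hence $t_{l+1}<t_l$.

Let $\sigma_x=\gamma_x|_{(t_{l+1},t_l)}$. Its image under $g^l$ joins a point of
$g^{-1}(\KK)\sm\KK$ to $K_i$, so by \eqref{eq:collars} it crosses $B_i'\sm K_i$.
There are at most $15$ neighbors, so the images of the $\sigma_x$ have width at
most $15\cdot4W$. Each $\sigma_x$ lies in $P_l$. By \eqref{eq:two} and (W4), the
family $\{\sigma_x\}_{x\in E}$ has width at most $120\,W$. By (W2), its width is
the integral in the statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
For $x\in E$, the $k$ positive numbers $t_l(x)-t_{l+1}(x)$, $0\le l<k$, have sum
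at most $1$. So their reciprocals have sum at least $k^2$. Summing Lemma
\ref{lem:cut} over $l$ gives $k^2|E|\le120\,kW$. Together with \eqref{eq:E}, this
proves \eqref{eq:goal}.
\end{proof}

\appendix
\section{Extremal width}\label{app}

\subsection{Standard rules}

The width $\WW(\Gamma)$ is the infimum of the areas of the conformal metrics that
give every path of $\Gamma$ length at least $1$; see \cite[Chapter 4]{Ah}. If $K$
is a full continuum in a disk $V$, then $\WW(V,K)=1/\mmod(V\sm K)$.
\begin{enumerate}
\item[(W1)] If every path of $\Gamma$ has a subpath in one of
$\Gamma_1,\dots,\Gamma_n$, then $\WW(\Gamma)\le\sum\WW(\Gamma_i)$.
\item[(W2)] In a flat cylinder, a measurable family consisting of one vertical
segment of length $s(x)$ over each $x\in E$ has width $\int_E dx/s(x)$.
\item[(W3)] If every path of $\Gamma$ has $r$ distinct lifts in $\Gamma'$ under a
finite holomorphic covering, then $\WW(\Gamma')\ge r\,\WW(\Gamma)$.
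\item[(W4)] If the paths of $\Gamma'$ lie in a Borel set on which a holomorphic
map $h$ is at most $r$-to-one, then $\WW(\Gamma')\le r\,\WW(h(\Gamma'))$.
\end{enumerate}
For (W3), push forward the area form of an admissible metric and apply the
Cauchy--Schwarz inequality. For (W4), pull back an admissible metric and restrict
it to the given set.

\subsection{The near-degenerate regime}

The next two results are stated in the introduction of \cite{KL:QA}. Another proof
of the second has recently been given by Drach \cite{Dr}.

\begin{QA}
For every $n$ there is $T$ with the following property. Let $K_1,\dots,K_n$ be
disjoint full continua in a disk $V$, and set
\[
 X=\WW\Bigl(V,\bigcup_jK_j\Bigr),\quad Y=\sum_j\WW(V,K_j),\quad
 Z=\sum_j\WW\Bigl(V\sm\bigcup_{i\ne j}K_i,\ K_j\Bigr).
\]
If $Y>T$, then $Y^2\le2XZ$.
\end{QA}

\begin{CL}
For every $\eta\in(0,1]$ and every $d_0$ there is $T$ with the following property.
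Let $K\subset B\subset V$ and $K'\subset B'\subset V'$, where $K,K'$ are full
continua and the other four sets are disks. Let $h\colon V'\to V$ be a proper
holomorphic map of degree at most $d_0$. Suppose that it restricts to a proper map
$B'\to B$ of degree $d$, and that $B'\cap h^{-1}(K)=K'$. If $w=\WW(V',K')$
satisfies $w>T$ and $\WW(B,K)<w/\eta$, then
\[
 w\le2\eta^{-1}d^2\,\WW(V,K).
\]
\end{CL}

In \cite{KL:QA} all the sets involved are Jordan disks. The versions above follow
by exhausting the domains from inside and approximating the continua from outside
by smooth Jordan disks, since all the widths converge.

\end{document}
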